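# An Optimal Rank-One Cutting-Plane Method, with Memory and Time Lower Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The subgradient method has cheap iterations but needs $\epsilon^{-2}$ oracle calls. The ellipsoid method spends $O(n^2)$ operations per call but needs $n^2\log(1/\epsilon)$ calls. We prove three results about what can be done beyond these two methods.

1. A deterministic method based on rank-one updates attains the optimal number of calls, $O(n\log(2+1/(\epsilon\sqrt n)))$ for $\epsilon\le n^{-1/2}$. It takes $O(n^2)$ amortized operations per call and produces accuracy certificates.
2. At any inverse-polynomial accuracy, every randomized feasibility algorithm with $n^{2-\delta}$ bits of memory needs $\Omega(\epsilon^{-2})$ calls. The subgradient method is therefore optimal, up to a constant factor, among all such algorithms.
3. Under the Online Matrix–Vector hypothesis, no algorithm solves the feasibility problem in time $O(n^{3-\gamma})$ with $\gamma>0$.

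## 1. Introduction

### 1.1 The problem

Let $B$ be the Euclidean unit ball of $\mathbb R^n$. In the *feasibility problem*, an unknown convex set $K\subseteq B$ contains a ball of known radius $\epsilon$. Given a query $x$, an oracle either reports that $x\in K$ or returns some $g\ne0$ with $\langle g,x-z\rangle\ge0$ for all $z\in K$. The goal is to query a point of $K$.

A more general goal is an *accuracy certificate* [NOR, RN]. For queries $x_i$, unit replies $g_i$ and a probability vector $\lambda$, put
$$\operatorname{gap}(\lambda)=\max_{z\in B}\sum_i\lambda_i\langle g_i,x_i-z\rangle .$$
As long as all replies are separators for $K$, every $\lambda$ has gap at least $\epsilon$. A method that drives the gap below $\epsilon$ therefore solves the feasibility problem.

Such a method also solves convex minimization problems, convex–concave saddle-point problems and monotone variational inequalities. Suppose the domain lies in $B$ and contains a ball of radius $r$, and the problem's vector field satisfies $\langle g(x),z-x\rangle\le\nu$ on it. Then a gap $\Delta<r$ yields a solution with error at most $\nu\Delta/(r-\Delta)$ [RN, §2].

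### 1.2 Previous results

**Algorithms.** The optimal number of calls is $\Theta(\epsilon^{-2})$ for $\epsilon\ge n^{-1/2}$. For smaller $\epsilon$, the classical lower bound is $\Omega(n\log(2+1/(\epsilon\sqrt n)))$ [NY]. Rodomanov and Nesterov [RN] combined the subgradient and ellipsoid methods into one method with essentially the better of the two rates. At high accuracy, that rate is still a factor $n$ from optimal.

In the table, constants are omitted and $\omega$ is the matrix multiplication exponent.

| Method | Calls | Amortized work per call | Type |
|---|---|---|---|
| Subgradient | $\epsilon^{-2}$ | $n$ | deterministic |
| Subgradient ellipsoid [RN] | $\min\{\epsilon^{-2},n^2\log(1/\epsilon)\}$ | $n^2$ | deterministic |
| Vaidya [V] | $n\log(n/\epsilon)$ | $n^\omega$ | deterministic |
| Lee–Sidford–Wong [LSW] | $n\log(n/\epsilon)$ | $n^2\log^{O(1)}(n/\epsilon)$ | randomized |
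| Jiang–Lee–Song–Wong [JLSW] | $n\log(n/\epsilon)$ | $n^2$ | randomized, fast matrix multiplication |
| **Theorem 1** | $n\log(2+1/(\epsilon\sqrt n))$ | $n^2$ | deterministic, rank-one updates |

The gap between randomized $n^3$ and deterministic $n^{\omega+1}$ total time persists in recent work such as [EN].

**Memory.** Woodworth and Srebro [WS] asked how the number of calls depends on the available memory. The first superlinear memory bound is due to Marsden, Sharan, Sidford and Valiant [MSSV]. See [MNS] for recent bounds on function minimization and [YB] for feasibility at very high accuracy.

For feasibility with $n^{1+\eta}$ bits and $e^{-n^{o(1)}}\le\epsilon\le n^{-1/2}$, Blanchard [B] proved the lower bounds
$$n^{-0.01\eta}\,\epsilon^{-2\frac{1-\eta}{1+1.01\eta}+o(1)}\ \ \text{(deterministic)},\qquad n^{-2\eta}\,\epsilon^{-2(1-4\eta)+o(1)}\ \ \text{(randomized)}.$$
These match the exponent of the subgradient method only for nearly linear memory. The randomized bound becomes trivial at $n^{5/4}$ bits.

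**Time.** Jiang, Lee, Song and Wong [JLSW] conjectured that feasibility requires $\Omega(n^3\log(n/\epsilon))$ time. As evidence, they cited conditional lower bounds for the matrix maintenance tasks used by known methods.

### 1.3 New results

**Theorem 1.** *There is a deterministic algorithm with the following property. Whatever unit vectors the oracle returns, for every integer $j\ge1$ it finds, within $500nj$ calls, weights $\lambda$ with*
$$\operatorname{gap}(\lambda)\le\frac1{\sqrt n\,(e^j-1)} .$$
*It uses $O(n^3j)$ operations $+,-,\times,/,\sqrt{\ }$ and comparisons. It stores $O(n^2)$ numbers, plus $O(1)$ per call if $\lambda$ is to be written out.*

In particular, the algorithm solves the feasibility problem in $500n\lceil\ln(2+1/(\epsilon\sqrt n))\rceil$ calls.

An *$S$-bit algorithm* keeps a state in $\{0,1\}^S$ between calls. Its query is an arbitrary measurable function of the state, the call number and a random string. Its next state may also depend on the reply. The random string is not charged to memory.

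**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $0<\epsilon<1$, and let $P\ge1$ be an integer with*
$$n\epsilon^{2/P}\ge\ln(1/\epsilon)+PS/n. \tag{1}$$
*Then every $S$-bit algorithm that solves the feasibility problem with probability at least $2/3$ needs at least $(CP)^{-P}\epsilon^{-2}$ calls.*

*Consequently, for fixed $\delta\in(0,1)$ and $S\le n^{2-\delta}$, it needs $\Omega(\epsilon^{-2})$ calls if $\epsilon\ge n^{-O(1)}$, and $\Omega(\epsilon^{-2+o(1)})$ calls if $\epsilon\ge e^{-n^{o(1)}}$.*

This determines the tradeoff apart from a narrow window near $n^2$ bits. Let $\epsilon=n^{-a}$ with $a>1/2$ fixed. The optimal number of calls is $\Theta(\epsilon^{-2})$ for every memory size from $O(n\log n)$ up to $n^{2-\delta}$ bits. With $O(n^2\log n)$ bits it is $\Theta(n\log n)$.

The *Online Matrix–Vector (OMv) hypothesis* [HKNS] concerns randomized algorithms on a word RAM with $O(\log n)$-bit words. A matrix $M\in\{0,1\}^{n\times n}$ may be preprocessed in polynomial time. Then $n$ vectors $u\in\{0,1\}^n$ arrive, and each Boolean product $Mu$ must be output before the next vector is seen. The hypothesis says that this cannot be done with probability $2/3$ in total time $O(n^{3-\gamma})$ for any $\gamma>0$.

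**Theorem 3.** *Assume the OMv hypothesis, and let $\gamma>0$. No randomized word-RAM algorithm solves the feasibility problem with $\epsilon=n^{-6}$, with probability $2/3$, in time $O(n^{3-\gamma})$. Here each call is charged $n$ steps for writing the query, and the oracle's own work is free.*

Conditionally on OMv, this proves the conjecture of [JLSW] at inverse-polynomial accuracy, up to subpolynomial factors.

**Scope.** The lower bounds use the oracle's freedom to choose among separating vectors. In Theorem 2, the reply is a function, fixed in advance, of the query and the call number. This is the model of [B]. In Theorem 3, the set $K$ is fixed in advance, but replies may depend on earlier queries. Neither theorem covers minimization of a fixed convex function with exact function values, and the question of [WS] remains open in that setting.

Notation in each of the following sections is local to that section.

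## 2. Proof of Theorem 1

In the formulation of [RN], an ellipsoid step for a cut $s(z)\ge0$ adds a multiple of $s(z)(s(z)-U)$ to a quadratic model. There $U$ is a valid upper bound on $s$ over the localizer.

We replace $U$ by an optimistic guess. The resulting step is Shor's space dilation [Sh] with a constant coefficient. When a guess proves wrong, we reduce the weight of that cut. The main point is that most cuts are never revised, and those cuts alone increase the determinant enough. Lazily updated weights appear in [AV], and removing cuts of low leverage is due to Vaidya [V].

### 2.1 Cuts and certificates

Rescale so that $B$ has radius $\sqrt n$. A *cut* is a convex combination of the functions $z\mapsto\langle g,x-z\rangle$ supplied by the oracle. Write the stored cuts as $s_i(z)=b_i-\langle g_i,z\rangle$, so that $\|g_i\|\le1$. For weights $y_i>0$, define
$$D(y)=\min_z\Big[\tfrac12\|z\|^2-\sum_i y_is_i(z)\Big]=-\sum_iy_ib_i-\tfrac12\Big\|\sum_iy_ig_i\Big\|^2,$$
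$$V(y)=I+\sum_iy_i^2g_ig_i^{\mathsf T}.$$

**Lemma 4.** *For $\|z\|\le\sqrt n$ we have $\sum_i y_is_i(z)\le n/2-D(y)$. Moreover,*
$$\sum_i y_i\ge n\big((\det V(y))^{1/(2n)}-1\big).$$

*Proof.* The first claim follows from the definition of $D$. For the second, let $\sigma_1,\dots,\sigma_n$ be the singular values of the matrix with columns $y_ig_i$, padded with zeros if necessary. The triangle inequality for the nuclear norm gives $\sum_l\sigma_l\le\sum_i y_i$. Hence
$$(\det V)^{1/2}=\prod_l\sqrt{1+\sigma_l^2}\le\prod_l(1+\sigma_l)\le\Big(1+\frac1n\sum_iy_i\Big)^n.\qquad\blacksquare$$

If $D(y)>n/2$ ever holds, the normalized weights have negative gap and the algorithm stops. We test this after every change of $y$, and assume below that it does not happen.

### 2.2 The model

Each stored cut also has a *reference weight* $u_i>0$ and a *mass* $\tau_i\in\{1,48\}$. Put $w_i=u_i^2/\tau_i$ and
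$$\mathcal L(z,y)=\tfrac12\|z\|^2-\sum_iy_is_i(z)-\sum_i\frac{(y_i-u_i)^2}{2w_i}.$$
Unconstrained minimization in $z$ and maximization in $y$ give, respectively,
$$F(y)=D(y)-\tfrac12\sum_i\tau_i\Big(\frac{y_i}{u_i}-1\Big)^2,$$
$$Q(z)=\tfrac12\|z\|^2+\sum_i\Big(\tfrac12w_is_i(z)^2-u_is_i(z)\Big).$$
The quadratic $\mathcal L$ is strongly convex–concave. It has a unique saddle point $(x,\hat y)$, and $\max F=F(\hat y)=Q(x)=\min Q$. Explicitly,
$$G=I+\sum_iw_ig_ig_i^{\mathsf T},\qquad x=G^{-1}\sum_i(w_ib_i-u_i)g_i,\qquad \hat y_i=u_i-w_is_i(x). \tag{2}$$

### 2.3 The algorithm

The algorithm keeps an explicit vector $y$ and uses one subroutine.

**Recenter.**

1. For every $i$ with $y_i\le u_i/2$, set $u_i:=y_i$. Call this a *reset* of cut $i$.
2. Compute $x$ and $\hat y$ from (2). If $y=\hat y$, return.
3. Move $y$ along the segment towards $\hat y$. Stop at $\hat y$ or at the first point where some $y_i=u_i/2$. Go to step 1.

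The algorithm runs in epochs. An epoch starts with at most $n+1$ *old* cuts and positive weights satisfying $D(y)\ge-n/2$. The first epoch starts with no cuts.

**Epoch.**

1. Give each old cut mass $48$ and reference weight $u_i=y_i$. Recenter.
2. Repeat $500n$ times:
   - Query $x$ and receive a unit vector $g$.
   - Add the *new* cut $\langle g,x-z\rangle$ with mass $1$ and reference weight $u=\frac14(g^{\mathsf T}G^{-1}g)^{-1/2}$, where $G$ is the matrix before the insertion.
   - Set $y$ equal to the new $\hat y$. Recenter.
3. While more than $n$ cuts remain, remove one with the least leverage $y_i^2g_i^{\mathsf T}V^{-1}g_i$. Here $V$ is formed from the cuts that currently remain.
4. Add one cut equal to the $y$-weighted average of the removed cuts, with weight equal to their total weight.
5. Divide all weights $y_i$ by $32$.

### 2.4 Analysis

**Lemma 5.** *An insertion decreases $F(y)$ by exactly $1/34$. Throughout steps 1 and 2 of an epoch, $y_i\ge u_i/4$ for all $i$.*

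*Proof.* Before an insertion, $y=\hat y$ and $y_i>u_i/2$. The new model at $x+h$ equals
$$Q(x)+\tfrac12h^{\mathsf T}Gh+u\langle g,h\rangle+\tfrac12u^2\langle g,h\rangle^2,\qquad\text{where } u^2g^{\mathsf T}G^{-1}g=\tfrac1{16}.$$
Its minimum is $Q(x)-1/34$, attained at $h=-\frac{16}{17}uG^{-1}g$. Since $\max F=\min Q$, this proves the first claim.

By (2), the new cut gets weight $16u/17$. Every other weight changes by
$$w_i|\langle g_i,h\rangle|\le\sqrt{w_i}\,\sqrt{h^{\mathsf T}Gh}\le u_i/4 .$$
So $y_i\ge u_i/4$ holds after the insertion. Recenter preserves this inequality. ∎

**Lemma 6.** *Throughout steps 1 and 2 of an epoch, $D(y)\ge-16n$. The numbers of resets of new and old cuts satisfy*
$$N_{\rm new}+48N_{\rm old}\le128n .$$

*Proof.* Initially $F(y)=D(y)\ge-n/2$. Moving towards $\hat y$ does not decrease the concave function $F$. A reset of cut $i$ removes a penalty of at least $\tau_i/8$. With Lemma 5, at all times,
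$$\frac n2\ \ge\ D(y)\ \ge\ F(y)\ \ge\ -\frac n2-\frac{500n}{34}+\frac{N_{\rm new}+48N_{\rm old}}8 .$$
Both claims follow because $500/34<15$. ∎

Every move in Recenter is followed by a reset or a return. Lemma 6 therefore also shows that Recenter terminates.

**Lemma 7.** *An epoch ends with $n+1$ cuts and $D(y)\ge-n/2$. It multiplies $\det V(y)$ by at least $e^{3n}$.*

*Proof.* Steps 3 and 4 together preserve the function $\sum_i y_is_i$, and hence preserve $D$. Since $D$ is concave and $D(0)=0$, we get $D(y/32)\ge D(y)/32\ge-n/2$.

Let $V_0$ be the initial value of $V$. Let $G_{\rm old}=I+\sum_{i\text{ old}}w_ig_ig_i^{\mathsf T}$, evaluated at the end of step 2. At the start of the epoch this expression was $\succeq V_0/48$. By Lemma 5, a reset divides one $w_i$ by at most $16$. The determinant is affine in $w_i$ with nonnegative coefficients, so it is also divided by at most $16$. Thus
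$$\det G_{\rm old}\ge16^{-N_{\rm old}}\,48^{-n}\det V_0 .$$

Let $J$ be the set of new cuts that are never reset, ordered by insertion time. For $j\in J$, put
$$G_j=G_{\rm old}+\sum_{i\in J,\ i<j}u_i^2g_ig_i^{\mathsf T}.$$
Reference weights only decrease during an epoch. So the actual matrix $G$ just before cut $j$ was inserted satisfied $G\succeq G_j$. It follows that $u_j^2g_j^{\mathsf T}G_j^{-1}g_j\ge1/16$. Adding $u_j^2g_jg_j^{\mathsf T}$ to $G_j$ therefore multiplies its determinant by at least $17/16$.

We have $|J|\ge500n-N_{\rm new}$ and $16\le(17/16)^{48}$. By Lemma 6, at the end of step 2,
$$\det G\ge(17/16)^{500n-N_{\rm new}-48N_{\rm old}}\,48^{-n}\det V_0\ge(17/16)^{372n}\,48^{-n}\det V_0 .$$
At that time $y_i>u_i/2$, so $V\succeq G/4$.

In step 3, the leverages of the remaining $m$ cuts sum to at most $n$. Removing a cut multiplies $\det V$ by one minus its leverage, hence by at least $1-n/m$. There are at most $502n$ cuts, so all removals together lose a factor of at most $\binom{502n}{n}\le(502e)^n$.

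Step 4 does not decrease $\det V$, and step 5 loses a factor of at most $32^{2n}$. In total, $\frac1n\ln\det V$ increases by at least
$$372\ln\tfrac{17}{16}-\ln192-\ln(502e)-\ln1024\ >\ 22.55-5.26-7.22-6.94\ >\ 3.\qquad\blacksquare$$

*Proof of Theorem 1.* After $j$ epochs, Lemmas 4 and 7 give $\sum_i y_i\ge n(e^j-1)$ and $\sum_i y_is_i(z)\le n$ on the ball of radius $\sqrt n$. Normalizing the weights and undoing the scaling gives the stated gap.

An epoch stores $O(n)$ cuts. It inverts two matrices directly, at the beginning of steps 1 and 3. It then performs $O(n)$ insertions, resets and removals. Each of these changes $G$ or $V$ by rank one, so the Sherman–Morrison formula updates the inverse in $O(n^2)$ operations. In step 3, the same formula updates each leverage in $O(n)$ operations. Each of the $O(n)$ evaluations of (2) or $D$ costs $O(n^2)$. An epoch therefore costs $O(n^3)$.

To write out $\lambda$, record the averaging coefficients from step 4 and expand them in reverse order. Each cut is merged at most once, so this takes $O(nj)$ numbers and operations. ∎

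### 2.5 Finite precision

To compare Theorem 1 with the lower bounds, we check that $O(\log(n/\epsilon))$-bit numbers suffice. Write poly for $(n/\epsilon)^{O(1)}$.

Stop as soon as $\sum_i y_i\ge17n/\epsilon$. By Lemmas 4 and 6, the gap is then below $\epsilon$. Until then $\sum_i u_i\le4\sum_i y_i\le\text{poly}$, so $G$ and $V$ lie between $I$ and $\text{poly}\cdot I$. Every query equals $-\sum_i y_ig_i$, so $|b_i|\le\text{poly}$.

The reference weights are also bounded below. A new cut has $u_i\ge1/4$. A reset occurs only after $\hat y_i\le u_i/2$, that is, after $u_is_i(x)\ge\tau_i/2$. Apart from resets, $u_i$ falls by at most a factor $64$ per epoch. Hence $u_i\ge1/\text{poly}$ throughout.

Now round stored numbers to multiples of $\rho$. Always reset an index that stops a move, and treat a completed move as reaching $\hat y$. If $H$ is a stored approximation to $G^{-1}$, its exact Sherman–Morrison update is $(H^{-1}+\Delta G)^{-1}$. Each rounded update therefore *adds* at most $\rho\cdot\text{poly}$ to $\|H^{-1}-G\|$. The same holds for $V$.

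There are poly many steps, and $x,\hat y$ are recomputed from (2). So the errors in $F$, $D$, the ratios $y_i/u_i$, the leverages, the log-determinants and the cuts are all at most $\rho\cdot\text{poly}$. For a suitable $\rho=1/\text{poly}$, the strict numerical inequalities in Lemmas 6 and 7 absorb them.

Thus, for $\epsilon\ge n^{-O(1)}$, the method takes $O(n^3\log n)$ word operations and $O(n^2\log n)$ bits.

## 3. Proof of Theorem 2

We use Blanchard's architecture [B] of several hidden matrices, each tested through a periodically resampled probe. The principle that a small memory cannot produce many independent near-null vectors comes from [MSSV].

The new step is the rewinding argument in Lemma 9. It confines near-null queries to a neighborhood of a low-dimensional subspace that is independent of the next probe. As a result, each layer multiplies the number of calls by roughly the square of the factor it costs in accuracy.

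### 3.1 Parameters

Take $C=320\cdot10^8$. We may assume $\epsilon^{-2/P}>CP$, since otherwise the claimed bound is at most $1$. Then $\ln(1/\epsilon)\ge P$, and (1) gives $n\ge CP$. Set
$$l=\lceil10^8n\epsilon^{2/P}\rceil,\quad m=2\Big\lfloor\frac n{40P}\Big\rfloor,\quad q=\Big\lfloor\frac m{2l}\Big\rfloor,\quad r=\Big\lfloor\frac l{16}\Big\rfloor,\quad T=q^P,$$
$$\epsilon_p=\epsilon\,\big(800\sqrt{n/l}\big)^{p-1}\qquad(1\le p\le P+1).$$
We have $m\ge n/(40P)$ and $l\le2\cdot10^8n\epsilon^{2/P}$, so $q\ge\epsilon^{-2/P}/(CP)>1$. Hence
$$(CP)^{-P}\epsilon^{-2}\le T\le\epsilon^{-2},\qquad \epsilon\le\epsilon_p\le\epsilon_{P+1}\le0.08^P<\tfrac18 .$$
From (1) we also get
$$m\ge2l,\qquad l\ge10^8,\qquad S\le mr/2,\qquad PT\le\epsilon^{-3}\le e^{l/10^7}. \tag{3}$$
We show that $T$ calls do not suffice.

### 3.2 The instance

Let $A_1,\dots,A_P$ be independent $m\times n$ matrices with independent $N(0,1/(9n))$ entries. For each $p$, divide the times $1,\dots,T$ into consecutive *$p$-blocks* of length $q^{p-1}$. Give each $p$-block an independent *probe*, an $l\times m$ matrix with independent $N(0,1/(9m))$ entries. Let $\Pi_p(t)$ be the probe of the $p$-block containing $t$.

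For an $a\times b$ standard Gaussian matrix with $a\ge b$, each of the events
$$\sigma_{\max}>\sqrt a+\sqrt b+t,\qquad \sigma_{\min}<\sqrt a-\sqrt b-t$$
has probability at most $e^{-t^2/2}$ [DS, Theorem II.13]. So each $A_p$ and each probe has norm at most $1$, except with probability $e^{-m/2}$. Also, for a fixed subspace $Z\subseteq\mathbb R^m$ of dimension at most $r$, a probe $\Pi$ satisfies
$$\|z\|\le6\sqrt{m/l}\,\|\Pi z\|\qquad\text{for all }z\in Z, \tag{4}$$
except with probability $e^{-l/32}$.

A query $x$ at time $t$ *passes test $p$* if $\|\Pi_p(t)A_px\|\le\epsilon_p$.

**Reply rule.** If $x$ fails some test, let $p$ be the first such test, put $E=\Pi_p(t)A_p$, and return $E^{\mathsf T}Ex$. Otherwise return $-e_1$.

Call a query a *win* if it passes all tests and $\langle e_1,x\rangle\ge1/8$.

Let $x^*$ be half the orthogonal projection of $e_1$ onto $\bigcap_p\ker A_p$. Let $K\subseteq B$ be the ball of radius $\epsilon$ about $x^*$. The expected squared distance from $e_1$ to the common kernel is $Pm/n\le1/20$. By Markov's inequality, $\langle e_1,x^*\rangle\ge1/4$ with probability at least $0.9$.

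Call the instance *proper* if this inequality holds and all matrices and probes have norm at most $1$. By (3), the instance is proper with probability at least $0.89$.

On a proper instance, the rule strictly separates every non-winning query from $K$. Indeed, for $g=E^{\mathsf T}Ex$,
$$\langle g,x-x^*\rangle=\|Ex\|^2>\epsilon\|Ex\|\ge\epsilon\|g\|,$$
and for $g=-e_1$ we have $\langle g,x-x^*\rangle>1/8>\epsilon$. We obtain a valid oracle by following the rule at non-winning queries and answering wins correctly in any fixed way.

It now suffices to prove the following claim.

**Claim.** *An $S$-bit algorithm run against the reply rule wins within $T$ calls with probability at most $0.01$.*

Given the claim, with probability at least $0.88$ the instance is proper and the algorithm does not query $K$. By averaging, some fixed proper instance makes it fail with probability greater than $1/3$.

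### 3.3 Proof of the claim

Put $\theta_p=13\sqrt{m/l}\,\epsilon_p$, and call $x$ *$p$-null* if $\|A_px\|\le\theta_p$. By convention, every point is $0$-null. Call a sequence *$p$-independent* if each of its points has distance greater than $\epsilon_{p+1}$ from the span of its predecessors.

**Lemma 8.** *Fix an $(m/2)\times m$ matrix $U$ with orthonormal rows and a $p$-independent sequence $z_1,\dots,z_j$. Then*
$$\Pr\big[\|UA_pz_i\|\le\theta_p\text{ for all }i\big]\le e^{-mj}.$$

*Proof.* Given the preceding images, $UA_pz_i$ is Gaussian with covariance $d^2I/(9n)$ for some $d>\epsilon_{p+1}$. The probability of a centered ball is largest when the mean is zero. Moreover,
$$9n\theta_p^2/\epsilon_{p+1}^2=1521m/640000\le m/400 .$$
The Chernoff bound $\Pr[\chi^2_k\le\alpha k]\le(e\alpha)^{k/2}$ bounds the conditional probability by $(e/200)^{m/4}\le e^{-m}$. ∎

Call a query a *$p$-cheat* if it is $(p-1)$-null and passes test $p$, but is not $p$-null.

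**Lemma 9.** *Fix $0\le p<P$ and a $(p+1)$-block. The probability that $\|A_{p+1}\|\le1$ and the block contains a $(p+1)$-cheat is at most $4e^{-l/32}$.*

*Proof.* If $p=0$, the block has one query $x$, and its probe is independent of $A_1x$. The result follows from (4).

Let $p\ge1$, and let $\Pi$ be the probe of the block. Condition on the algorithm's random string, all other probes, and all $A_{p'}$ with $p'\ne p$. Assume $\|A_{p+1}\|\le1$.

The block uses $q$ probes of level $p$, which have at most $m/2$ rows in total. Choose an $(m/2)\times m$ matrix $U$ with orthonormal rows orthogonal to all these rows. Condition also on $(I-U^{\mathsf T}U)A_p$.

The remaining random objects are the independent Gaussian matrices $A'=UA_p$ and $\Pi$. They have two properties:

- Inside the block, the reply rule does not depend on $A'$.
- The actual memory state at the start of the block is a function of $A'$ alone.

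Take $N=\lfloor e^{m/8}\rfloor$ independent copies $\Pi^1,\dots,\Pi^N$ of $\Pi$. For each state $s\in\{0,1\}^S$, run the block from $s$ once with each copy. Let $X_s$ be the set of all resulting queries. The sets $X_s$ are independent of $A'$, and $|X_s|\le NT\le e^{m/4}$ by (3).

A $p$-null point $x$ satisfies $\|A'x\|\le\theta_p$. By Lemma 8, except with probability
$$2^S(NT)^re^{-mr}\le e^{-mr/4},$$
no $X_s$ contains a $p$-independent sequence of $r$ points that are all $p$-null.

Now scan, in order, the $N$ runs that start from the actual state. Start with $W=\{0\}$. Whenever a $p$-null query has distance greater than $\epsilon_{p+1}$ from $W$, enlarge $W$ by adding that query to its span. Let $W_i$ be the subspace just before run $i$. It is independent of $\Pi^i$.

Call run $i$ *good* if all of the following hold:

- $\dim W_i<r$, and the run does not enlarge $W$;
- $\|\Pi^i\|\le1$;
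- $\Pi^i$ satisfies (4) on $Z=A_{p+1}W_i$.

Outside the exceptional event above, $W$ is enlarged fewer than $r$ times in total. Therefore
$$\frac1N\sum_i\Pr[\text{run }i\text{ is not good}]\le e^{-mr/4}+\frac rN+e^{-m/2}+e^{-l/32}\le4e^{-l/32}.$$

Consider a $p$-null query $x$ in a good run $i$ that passes test $p+1$. Write $x=w+h$ with $w\in W_i$ and $\|h\|\le\epsilon_{p+1}$. Then $\|\Pi^iA_{p+1}w\|\le2\epsilon_{p+1}$. By (4),
$$\|A_{p+1}x\|\le12\sqrt{m/l}\,\epsilon_{p+1}+\epsilon_{p+1}\le\theta_{p+1}.$$
So a good run contains no $(p+1)$-cheat. Finally, each pair $(A',\Pi^i)$ has the same distribution as $(A',\Pi)$. Every run therefore has the same probability of containing a cheat as the actual block. ∎

By Lemma 9, the probability of any cheat is at most $4PTe^{-l/32}+Pe^{-m/2}$. If there is no cheat, induction on $p$ shows that every win is $P$-null. A win also has norm at least $1/8>\epsilon_{P+1}$.

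The entire execution uses only $q$ probes of level $P$. Condition on the probes, and choose $U$ with rows orthogonal to the rows of these $q$ probes. All queries are then independent of $UA_P$. By Lemma 8 with $j=1$, the probability that some query of norm greater than $\epsilon_{P+1}$ is $P$-null is at most $Te^{-m}$.

By (3), these probabilities sum to less than $0.01$. This proves the claim and the first assertion of Theorem 2.

For the second assertion, take
$$P=\Big\lceil\frac{4\ln(1/\epsilon)}{\delta\ln n}\Big\rceil .$$
Then $n\epsilon^{2/P}\ge n^{1-\delta/2}$, so (1) holds for large $n$ in both cases. If $\epsilon\ge n^{-O(1)}$, then $P=O(1)$. If $\ln(1/\epsilon)\le n^{o(1)}$, then $P\ln(CP)\le O(1)+o(1)\ln(1/\epsilon)$. ∎

## 4. Proof of Theorem 3

We build a cheap oracle that leads a feasibility algorithm along a random path in the graph of $M$. To follow the path, the algorithm must compute one approximate product with $M$ per step.

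The oracle tests membership in the graph by Freivalds' method [F]. It answers queries far from the path with their own displacement, in the spirit of the wall function of [BJLLS]. Random self-reduction [BLR] and iterative refinement then give exact products.

Suppose an algorithm $\mathcal A$ contradicts the theorem, with $0<\gamma<1$. Run it in dimension $2n$, rescaled so that the outer radius is $R=(2n)^6$ and the inner radius is $1$. Let $t_0=\Theta(n^{3-\gamma})$ bound its running time. It makes at most $t_0/n$ calls. For large $n$, put
$$b=\lceil n^{\gamma/7}\rceil,\qquad k=\lfloor n/b^6\rfloor,\qquad L=bn^3,\qquad\mathcal B=\{-L,\dots,L\}^n .$$

During preprocessing, prepare polynomially many independent pairs of two kinds:

- $(\xi,M^{\mathsf T}\xi)$, with $\xi$ uniform in $\{-1,1\}^n$;
- $(r,Mr)$, with $r$ uniform in $\mathcal B$.

Each pair is used at most once. All products are over the integers.

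**Lemma 10.** *Let $a_1,\dots,a_k$ be independent uniform elements of $\mathcal B$. There is a procedure with total time $O(t_0\log^2n)$ that, unless it aborts, answers each $a_j$ before seeing $a_{j+1}$. It answers all $k$ inputs with probability at least $1/2$. Except with probability $n^{-\omega(1)}$, every answer it gives is a pair of integer vectors $(a_j',h_j)$ with*
$$\|a_j-a_j'\|_1\le Ln/b^2,\qquad\|h_j-Ma_j'\|_\infty\le8n^2 .$$

*Proof.* Put $c_j=a_1+\dots+a_j$ and $\rho=L\sqrt n/(2b^2)$. Let $K$ be the unit ball about $x^*=(c_k,Mc_k)$. Since $\|c_k\|\le n^{4.5}$ and $\|M\|\le n$, the set $K$ lies in the ball of radius $R$.

Start with $j=1$ and $v_0=y_0=0$. Simulate $\mathcal A$ for at most $t_0$ steps, and abort if the simulation ends before all inputs are answered. Handle each query $x$ as follows.

1. If a coordinate of $x$ exceeds $R$ in absolute value, return the corresponding signed coordinate vector. Otherwise round $x$ to a nearest integer point $\bar x=(v,y)$.
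2. Take $\lceil\log_2^2n\rceil$ fresh vectors $\xi$. If one has $|\langle\xi,y\rangle-\langle M^{\mathsf T}\xi,v\rangle|>4n^2$, return $g=\pm(-M^{\mathsf T}\xi,\xi)$, with the sign that makes $\langle g,\bar x\rangle$ positive.
3. While $\|v-c_j\|\le\rho$, do the following. Set $(v_j,y_j)=(v,y)$. Answer $a_j$ with $a_j'=v_j-v_{j-1}$ and $h_j=y_j-y_{j-1}$. If $j=k$, finish. Otherwise increase $j$ and read the next input.
4. Return $g=(v-c_j,0)$.

Each call costs $O(n\log^2n)$, and all passes through the loop in step 3 cost $O(kn)$ in total. This gives the time bound.

*Accuracy.* We always have $\|a_j-a_j'\|_1\le2\rho\sqrt n=Ln/b^2$. Suppose $\|y-Mv\|_\infty>4n^2$. Flipping the sign of $\xi$ in a largest coordinate of $y-Mv$ changes $\langle\xi,y-Mv\rangle$ by more than $8n^2$. So each $\xi$ triggers step 2 with probability at least $1/2$. Except with probability $n^{-\omega(1)}$, no such query reaches step 3. This gives the bound on $h_j$.

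*Validity of the replies.* Replies in step 1 clearly separate $x$ strictly from $K$. Since $\|x-\bar x\|+1\le2\sqrt n$, any other reply does so if
$$\langle g,\bar x-x^*\rangle>2\sqrt n\,\|g\|. \tag{5}$$
In step 2, $\langle g,x^*\rangle=0$ and $\|g\|\le2n^{3/2}$, so (5) holds.

In step 4, let $\theta=(v-c_j)/\|v-c_j\|$. Given the history, the unread vectors $a_{j+1},\dots,a_k$ are still independent and uniform. Hoeffding's inequality gives
$$\Pr\big[\langle\theta,c_k-c_j\rangle\ge\rho/2\big]\le\exp\Big(-\frac{\rho^2}{8kL^2}\Big)\le e^{-b^2/32}.$$
Outside this event, $\langle\theta,v-c_k\rangle>\rho/2\ge2\sqrt n$, which is (5).

*Completion.* Except with probability $n^{-\omega(1)}$, every reply strictly separates its query from $K$. Consider the valid oracle that follows the simulation until it finishes or proposes a reply that does not strictly separate, and answers correctly from that query on. Against this oracle, $\mathcal A$ queries a point of $K$ within $t_0$ steps with probability at least $2/3$. Such a point cannot be strictly separated from $K$. So the procedure finishes with probability at least $2/3-o(1)$. ∎

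We now compute exact products, assuming the accuracy bounds of Lemma 10 hold.

**One round.** Suppose $e\in\mathbb Z^n$ satisfies $\|e\|_1\le n^4=Ln/b$. Take a fresh pair $(r,Mr)$. Let $a\in\mathcal B$ be congruent to $e+r$ modulo $2L+1$, and put $d=e+r-a$.

The vector $a$ is uniform and independent of the past. Also $\Pr[d_i\ne0]\le|e_i|/(2L+1)$. Thus $d$ has at most $n/b$ nonzero entries in expectation, and we compute $Md$ directly in expected time $O(n^2/b)$.

Give $a$ to the procedure of Lemma 10, and receive $(a',h)$. Put $e^+=b(a-a')$. Then $\|e^+\|_1\le n^4$, and
$$\Big\|Me-(h-Mr+Md)-\frac1bMe^+\Big\|_\infty\le8n^2. \tag{6}$$

**One product.** Given $u\in\{0,1\}^n$, start with $e=n^3u$. Perform $J=\lceil14/\gamma\rceil$ rounds, replacing $e$ by $e^+$ each time. Sum (6) with weights $1,b^{-1},\dots,b^{1-J}$ and discard the last unknown product. This determines $n^3Mu$ with coordinate error at most
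$$16n^2+b^{-J}n^4\le17n^2<n^3/2 .$$
Rounding gives $Mu$ exactly, and hence the Boolean product. All numbers involved have $O(\log n)$ bits.

**Total time.** The $n$ products require $Jn$ rounds. Whenever the procedure finishes or aborts, start a fresh copy. Repeat an aborted round with a fresh $r$.

Given the past, each copy receives independent uniform inputs. With probability at least $1/2$, it therefore completes $k$ rounds or all remaining rounds. The expected number of copies is $O(n/k)=O(b^6)$, and the expected total time is
$$O\big(b^6t_0\log^2n+n^3/b\big)=O\big(n^{3-\gamma/7}\log^2n\big).$$

Stop at ten times this bound. By Markov's inequality and Lemma 10, all $n$ products are computed correctly with probability at least $9/10-o(1)$. This contradicts the OMv hypothesis. ∎
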